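\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Smooth finite dimensional attractors for the driven cubic Schr\"odinger equation in two and three dimensions, with weak damping confined to a boundary layer}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

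\begin{abstract}
\noindent On an interval, the weakly damped and driven cubic Schr\"odinger equation has a smooth global attractor of finite dimension, by work of Ghidaglia, Wang and Goubet. We prove the same for the defocusing equation in every smooth bounded domain of $\R^2$ or $\R^3$, with Dirichlet or Neumann conditions. The force may be arbitrarily large. The damping may be arbitrarily small, and may vanish outside an arbitrarily thin collar of the boundary. For positive damping the result holds on every compact manifold of dimension two or three. The main step is an estimate for the flux of energy towards short time scales along trajectories in the attractor.
\vskip.3cm
\noindent Key terms: nonlinear Schr\"odinger equation, global attractor, asymptotic smoothing, fractal dimension, localized damping
\end{abstract}

\section{Introduction}

This paper concerns the cubic Schr\"odinger equation in a bounded region, driven by a steady force and losing energy through a term of order zero. Such damping does not regularize solutions in finite time. We ask (a) whether all solutions of finite energy nevertheless approach a compact set, and (b) whether that set is finite dimensional and consists of smooth functions. We answer both questions affirmatively in dimensions two and three, by adapting a method that Geredeli, Lasiecka and Webster \cite{GLW} used for von Karman plates.

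\subsection{Equation and Energy}

Let $\Omega$ be a smooth compact Riemannian manifold of dimension $n\in\{2,3\}$ with smooth, possibly empty, boundary $\Gamma$. The main example is the closure of a bounded domain in $\R^n$. We study
\begin{equation}\label{nls}
iu_t+\Delta u+i\gamma(x)u=F(u)+f,\qquad F(u)=|u|^2u,
\end{equation}
where $f\in L^2(\Omega)$ does not depend on time. On $\Gamma$ we impose either $u=0$ or $\partial_\nu u=0$. The phase space $V$ is $H^1_0(\Omega)$ in the first case and $H^1(\Omega)$ in the second.

\begin{assumption}\label{ass}
The function $\gamma$ is smooth and nonnegative. There is a smooth real vector field $\bh$, vanishing near $\Gamma$, such that $\nabla\bh(\xi,\xi):=\nabla_\xi\bh\cdot\xi>0$ for all nonzero tangent vectors $\xi$ at points where $\gamma=0$.
\end{assumption}

If $\gamma>0$ everywhere, one takes $\bh=0$. If $\Omega\subset\R^n$, it suffices that $\gamma>0$ on $\Gamma$: take $\bh=\chi(x)x$, with a cut-off $\chi$ equal to $1$ near $\{\gamma=0\}$ and to $0$ near $\Gamma$.

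\medskip
\noindent\textbf{Notation:} We write $\|\cdot\|$ for the $L^2$ norm, and $\la u,v\ra=\re\int u\bar v$ for the real inner product and for the duality between $V'$ and $V$. Let $A=1-\Delta$ with the chosen boundary condition, and $\|u\|_j=\|A^{j/2}u\|$. Thus $\|\cdot\|_1$ and $\|\cdot\|_{-1}$ are the norms of $V$ and $V'$. The letters $K,M,N$ denote numbers in $\{1,2,4,\dots\}$, and $P_N$ is the spectral projector of $A^{1/2}$ on $[N,2N)$. We put $P_{\le K}=\sum_{N\le K}P_N$, $P_{>K}=1-P_{\le K}$ and $L=i\partial_t+\Delta$.

\medskip
The energy and its rate of dissipation are
\[
E(u)=\tfrac12\|\nabla u\|^2+\tfrac14\|u\|_{L^4}^4+\la f,u\ra,\qquad D(u)=\la E'(u),\gamma u\ra,
\]
where $E'(u)=-\Delta u+F(u)+f\in V'$. Equation \eqref{nls} reads $i(u_t+\gamma u)=E'(u)$. Since $V\subset L^6$, on bounded subsets of $V$ we have
\begin{equation}\label{lip}
\|F(u)-F(v)\|\lesssim\|u-v\|_1,\qquad \|F(u)-F(v)\|_{-1}\lesssim\|u-v\|.
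\end{equation}
The differential $F'(a)b=2|a|^2b+a^2\bar b$ is a symmetric operator on $\mathbb C=\R^2$, and
\begin{equation}\label{rem}
\mathcal R(a,b):=F(a+b)-F(a)-F'(a)b\quad\text{satisfies}\quad|\mathcal R(a,b)|\le3|a||b|^2+|b|^3.
\end{equation}
A \emph{solution} is a function $u$, locally bounded in time with values in $V$, which satisfies \eqref{nls} as a $V'$-valued distribution. It is locally Lipschitz in $V'$, continuous in $L^2$ and weakly continuous in $V$.

\subsection{Background and Literature}

For constant $\gamma>0$ on an interval, Ghidaglia \cite{Gh} constructed a finite dimensional attractor for the weak topology. Wang \cite{Wa} showed that it attracts strongly, using Ball's energy method \cite{Ba,MRW}. Goubet \cite{Go1} proved that the attractor of the finite energy flow is as smooth as the force permits.

Less is known in higher dimensions. Attractors were constructed by Abounouh \cite{Ab} in bounded planar domains and by Lauren\c cot \cite{La} in $\R^n$, $n\le3$. Their regularity was obtained in $\R^2$ \cite{Go2}, where the full dispersive estimates are available, and on thin two-dimensional domains \cite{AG}. We know of no proof of regularity and finite dimensionality for the finite energy attractor in a general bounded domain, in the plane or in space, even for constant $\gamma$. For localized damping and $f=0$, decay to zero was proved on closed surfaces \cite{DGL} and on certain closed three-manifolds \cite{Lau}, under geometric control and unique continuation hypotheses.

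In dimension three the definition of the flow already needs care. On closed manifolds it is due to Burq, G\'erard and Tzvetkov \cite{BGT}. With a boundary, Blair, Smith and Sogge \cite{BSS} treated nonlinearities of less than cubic growth, Planchon \cite{Pl} treated Dirichlet data in $H^s$ with $s>1$, and Ivanovici \cite{Iv} treated a model convex boundary. These results do not cover our setting, so we include a proof of the following prerequisite. It comes from a product estimate which the study of the attractor requires in any case.

\begin{proposition}\label{wp}
For every $u_0\in V$ there is a unique solution $u(t)=S_tu_0$ on $\R$ with $u(0)=u_0$. It belongs to $C(\R;V)$, and $E(u(t))$ is locally Lipschitz with
\begin{equation}\label{en}
\frac{d}{dt}E(u)=-D(u).
\end{equation}
Each $S_t$, $t\in\R$, is sequentially weakly continuous, and $(t,u_0)\mapsto S_tu_0$ is continuous from $[0,\infty)\times V$ to $V$.
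\end{proposition}

\subsection{Main Results}

Assumption \ref{ass} is in force throughout.

\begin{theorem}\label{t1}
For every $f\in L^2(\Omega)$, the dynamical system $(V,S_t)$ has a compact global attractor $\bA$.
\end{theorem}

Our principal result describes this set.

\begin{theorem}\label{t2}
(a) If $f\in H^m(\Omega)$ for an integer $m\ge0$, then $\bA$ is bounded in $H^{m+2}(\Omega)$. More precisely, for each $k\ge0$ the derivatives $\partial_t^ku(t)$ of the trajectories in $\bA$ are uniformly bounded in $H^{m+2}(\Omega)$. In particular $\bA\subset C^\infty(\Omega)$ if $f$ is smooth.

(b) For every $f\in L^2(\Omega)$, the fractal dimension of $\bA$ in $V$ is finite.
\end{theorem}

\begin{remark}
The gain of two derivatives over $f$ is optimal, since (a) and the equation give $\Delta u-f\in H^{m+2}$ on $\bA$. No unique continuation property is assumed.
\end{remark}

We take the following scheme from \cite{GLW}, which builds on work of Chueshov and Lasiecka \cite{CL}. A cut-off flux multiplier carries the damping from the collar to the interior without producing boundary traces. A full trajectory is compared with its own time translates, starting from $t=-\infty$, after a total derivative has been extracted from the critical term. Compactness of the attractor makes what remains small, and a quasistability estimate follows. Three obstacles arise for \eqref{nls}.

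(a) There is no gradient structure, so the velocity need not be small as $t\to-\infty$.

(b) The velocity lies only in $V'$. The remainder in the energy identity for a difference $z$ of solutions is of the form $\int u\,u_t\,z^2$, which is not defined at this regularity.

(c) The space-time estimate that we can prove in a general domain loses a logarithm, so the critical term cannot simply be absorbed.

\noindent We deal with (a) and (b) by comparing a trajectory with an \emph{average} of its translates. The remainder is then cubic in the increments, as in the commutator argument of Constantin, E and Titi \cite{CET}. For (c) we use Widman's hole-filling device \cite{Wi}, applied to time scales.

The argument gives no explicit bound on the dimension. We also leave open whether Assumption \ref{ass} can be replaced by the geometric control condition.

\section{Tools from Dynamical Systems}

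A \emph{global attractor} is a compact set $\bA$, with $S_t\bA=\bA$ for $t\ge0$, which attracts every bounded set uniformly. Its \emph{fractal dimension} is $\limsup_{r\to0}\log\mathcal N(r)/\log(1/r)$, where $\mathcal N(r)$ is the least number of sets of diameter at most $r$ that cover it. We use the standard existence criterion \cite{CL,Te}.

\begin{theorem}\label{crit}
Suppose that a continuous semigroup on a Banach space has a bounded absorbing set, and that $S_{t_j}\phi_j$ has a convergent subsequence whenever $\phi_j$ is bounded and $t_j\to\infty$. Then it has a global attractor.
\end{theorem}

The next statement is a simple case of the quasistability criterion of \cite{CL}.

\begin{theorem}\label{dim}
Let $\bA\subset V$ be bounded and let $S$ map $\bA$ onto itself, with
\[
\|S\phi-S\psi\|_1\le\tfrac14\|\phi-\psi\|_1+C_0\|\phi-\psi\|\qquad(\phi,\psi\in\bA).
\]
Then $\bA$ has finite fractal dimension in $V$.
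\end{theorem}

\begin{proof}
The embedding $V\subset L^2$ is compact. By scaling, there is $n_0$ such that any subset of $\bA$ of $V$-diameter at most $r$ splits into $n_0$ sets of $L^2$-diameter at most $r/(4C_0)$. Their images have $V$-diameter at most $r/2$. Hence $\mathcal N(r/2)\le n_0\,\mathcal N(r)$.
\end{proof}

\subsection{Plan of the Paper}

Section 3 proves the product estimate and constructs the flow. Section 4 introduces the localized multiplier and proves Theorem \ref{t1}. Section 5 is the core of the paper, and shows that $\bA$ is bounded in $H^2$. Section 6 derives quasistability from this bound and proves Theorem \ref{t2}.

\section{A Product Estimate}

\subsection{Two-Particle Multiplier}

We use a regularized form of the interaction Morawetz multiplier \cite{CKSTT,HTW}, with coefficients that are only Lipschitz.

\begin{lemma}\label{mor}
Let $G$ be a bounded, Lipschitz, uniformly positive real symmetric matrix function on $\R^3$. Let $J$ be a compact interval, $W\in C^1(J;H^2(\R^6))$, and
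\[
H=iW_t+\dv_x(G(x)\nabla_xW)+\dv_y(G(y)\nabla_yW).
\]
Then, uniformly in $r>0$ and $J$,
\[
\int_J\int_{|x-y|\le r}\Big(\frac{|(\nabla_x-\nabla_y)W|^2}{r}+\frac{|W|^2}{r^3}\Big)\lesssim\sup_J\|W\|\|\nabla W\|+\int_J\big(\|\nabla W\|+\|H\|\big)\|\nabla W\|.
\]
\end{lemma}

\begin{proof}
In the variables $\zeta=x-y$, $s=x+y$, the spatial operator is $\dv(\mathbb G\nabla)$, where $\mathbb G$ has diagonal blocks $G(x)+G(y)$ and off-diagonal blocks $G(x)-G(y)$. With $G_0(s)=2G(s/2)$, these blocks are $G_0+O(|\zeta|)$ and $O(|\zeta|)$. Put
\[
\rho=(G_0^{-1}\zeta\cdot\zeta+r^2)^{1/2},\qquad Z=(\zeta/\rho,0),\qquad b=\dv Z=2\rho^{-1}+r^2\rho^{-3}.
\]
Then $|Z|+|\nabla_sZ|\lesssim1$, $|\nabla_\zeta Z|+|b|+|\nabla_sb|\lesssim\rho^{-1}$ and $|\nabla_\zeta b|\lesssim\rho^{-2}$. The operator $\mathcal Z=Z\cdot\nabla+b/2$ is skew-symmetric. Hardy's inequality in $\zeta\in\R^3$ gives $\|W/\rho\|+\|\mathcal ZW\|\lesssim\|\nabla W\|$. Integration by parts yields
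\[
\frac12\frac d{dt}\la iW,\mathcal ZW\ra-\la H,\mathcal ZW\ra
=\re\int\Big(\mathbb G^{jk}\partial_kZ^l-\frac12Z\cdot\nabla\mathbb G^{jl}\Big)\partial_jW\,\partial_l\overline W+\frac14\int\mathbb G\nabla b\cdot\nabla|W|^2 .
\]
Up to an error $O(\|\nabla W\|^2)$, the first integral equals
\[
\int\big(\rho^{-1}G_0\nabla_\zeta W\cdot\nabla_\zeta\overline W-\rho^{-3}|\zeta\cdot\nabla_\zeta W|^2\big)\ \ge\ \int r^2\rho^{-3}\,G_0\nabla_\zeta W\cdot\nabla_\zeta\overline W,
\]
where we used the Cauchy--Schwarz inequality for $G_0$. Next, $\mathbb G\nabla b=(G_0\nabla_\zeta b,0)+O(\rho^{-1})$, and
\[
G_0\nabla_\zeta b=-(2\rho^{-3}+3r^2\rho^{-5})\zeta,\qquad\dv_\zeta(G_0\nabla_\zeta b)=-15r^4\rho^{-7}.
\]
By Hardy's inequality the second term is therefore $\frac{15}4\int r^4\rho^{-7}|W|^2+O(\|\nabla W\|^2)$. Integrate over $J$, and note that $\rho\sim r$ when $|\zeta|\le r$.
\end{proof}

Write $|v|_M=|v|+M^{-1}|\nabla v|$ pointwise. For Euclidean domains with Dirichlet conditions, estimates of the following kind are due to Planchon \cite{Pl}, who derived them from the virial identities of \cite{PV}. We follow his approach, but treat the boundary by reflection as in \cite{BSS}.

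\begin{lemma}\label{bil}
Let $M\le N$, $|J|\le1/N$, $v=e^{it\Delta}P_M\phi$ and $w=e^{it\Delta}P_N\psi$. Then
\[
\big\||v|_M|w|_N\big\|_{L^2(J\times\Omega)}\lesssim MN^{-1/2}\|\phi\|\|\psi\|.
\]
\end{lemma}

\begin{proof}
The case $n=2$ follows from the case $n=3$ on $\Omega\times S^1$, applied to functions independent of the last variable. So let $n=3$ and $\|\phi\|=\|\psi\|=1$.

Double $\Omega$ across $\Gamma$ in boundary normal coordinates. The reflected metric is Lipschitz. The odd (Dirichlet) or even (Neumann) extensions of $v,w$ are $C^{1,1}$ and solve the free equation on the double. In a chart, $\Delta$ is $\dv(G\nabla)$ plus a first order operator with bounded coefficients. Choose finitely many cut-offs $\chi$, each supported in a chart, such that the interiors of the sets $\{\chi=1\}$ cover $\Omega$. Extend each $G$ to $\R^3$ and apply Lemma \ref{mor} to $W=(\chi w)(x)(\chi v)(y)$. Here $\|W\|\lesssim1$ and $\|\nabla W\|+\|H\|\lesssim N$. Let $\iint_r$ denote integration over $t\in J$ and $x,y\in\Omega$ with $\operatorname{dist}(x,y)<r$. For some $r_0>0$ and all $r\le r_0$ we obtain
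\begin{equation}\label{b1}
\iint_r|w(x)|^2|v(y)|^2\lesssim r^3N,\qquad
\iint_r|\nabla w(x)|^2|v(y)|^2\lesssim rN+\iint_r|w(x)|^2|\nabla v(y)|^2.
\end{equation}

Fix $r=r_0/(2M)$. The functions $v_j=M^{-2j}\Delta^jv$ are free solutions of the same type as $v$, with $\|v_j\|\le4^j$, and they satisfy the boundary condition. Interior and boundary elliptic estimates on rescaled balls, with $H^4\subset C^2$, give
\begin{equation}\label{ell}
v^*(y)^2\lesssim M^3\sum_{j=0}^2\int_{\operatorname{dist}(\cdot,y)<r}|v_j|^2,\qquad v^*:=|v|_M+M^{-2}|\nabla^2v|.
\end{equation}
Hence the last integral in \eqref{b1} is $\lesssim M^2\sum_j\iint_{2r}|w(x)|^2|v_j(y)|^2\lesssim N/M$, and
\[
\iint_r\big(|\nabla w(x)|+M|w(x)|\big)^2|v(y)|^2\lesssim N/M.
\]
We apply this to each $v_j$ and use \eqref{ell} at $y=x$. This gives
\begin{equation}\label{b2}
\big\|v^*(|\nabla w|+M|w|)\big\|_{L^2(J\times\Omega)}^2\lesssim M^2N,
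\end{equation}
which handles the term $N^{-1}|\nabla w|$ in $|w|_N$. For the other term, let $\mu=|v|^2+M^{-2}|\nabla v|^2$ and $\tilde w=A^{-1}w$. Then $|\nabla\mu|\lesssim M(v^*)^2$ and $\|\tilde w\|\le N^{-2}$. Using \eqref{b2} for $w$ and for $\tilde w$,
\[
\int_J\!\int_\Omega\mu|w|^2=\int_J\!\int_\Omega\big(\nabla(\mu\bar w)\cdot\nabla\tilde w+\mu\bar w\tilde w\big)\lesssim M^2N\cdot N^{-2}.\qedhere
\]
\end{proof}

\subsection{Summation over Frequencies}

For a compact interval $I$ define
\[
\|v\|_{X(I)}=\|v\|_{L^\infty(I;V)}+\|Lv\|_{L^\infty(I;L^2)},\qquad
\|w\|_{Y(I)}^2=\int_I\big(\|w\|^2+\|Lw\|_{-1}^2\big),
\]
and let $\|\cdot\|_I$ be the norm of $L^2(I\times\Omega)$. Suppose that $u,v$ are solutions which stay in a fixed ball of $V$, and let $z=u-v$. Then \eqref{lip} gives
\begin{equation}\label{XY}
\|u\|_{X(I)}\lesssim1,\qquad\|z\|_{X(I)}\lesssim\sup_I\|z\|_1,\qquad\|z\|_{Y(I)}\lesssim\|z\|_I.
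\end{equation}

\begin{proposition}\label{prod}
Let $K\ge2$, and suppose that $P_Nw=0$ whenever $N|I|<1$. Then, with a constant depending only on $\Omega$,
\[
\|vw\|_I\lesssim\|v\|_{X(I)}\Big(\sqrt{\log K}\,\|w\|_{Y(I)}+K^{-1/2}\|w\|_{L^2(I;V)}\Big).
\]
\end{proposition}

\begin{proof}
Since $\|P_{>K}v\|_{L^3}\lesssim K^{-1/2}\|v\|_1$, the part $P_{>K}v$ contributes the second term. We may thus assume that $v=P_{\le K}v$ and $\|v\|_{X(I)}=\|w\|_{Y(I)}=1$. By approximation we may also assume that only finitely many $w_N=P_Nw$ are nonzero. Put $v_M=P_Mv$ and $y_N=\|w_N\|_{Y(I)}$, so that $\sum y_N^2=1$.

For $J\subset I$ let $[g]_J=\min_J\|g\|+\int_J\|Lg\|$. By Duhamel's formula and Minkowski's inequality, Lemma \ref{bil} applies to frequency localized functions which are not free solutions, with $[\,\cdot\,]_J$ in place of the norms of the data. Suppose that $\frac1{2N'}\le|J|\le\frac1{N'}$ and $M,N\le N'$. Then for every $t\in J$
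\begin{equation}\label{br}
M[v_M]_J\le\|v_M(t)\|_1+M/N'\le2,\qquad[w_N]_J\lesssim\sqrt{N'}\,\|w_N\|_{Y(J)}.
\end{equation}
By Cauchy--Schwarz, $\sum_{M\le N'}M[v_M]_J\lesssim\sqrt{\log K}$. If $w_N\ne0$ and $N'\ge N$, then $I$ can be partitioned into such intervals $J$.

\emph{Terms with $N<M\le K$.} Take $N'=M$ and sum the squares over $J$. We get $\|v_Mw_N\|_I\lesssim(N/M)y_N$. These terms contribute at most $C\sum_{N\le K}y_N\lesssim\sqrt{\log K}$.

\emph{Terms with $M\le N$.} Let $v^N=P_{\le N}v$, $T_N=v^Nw_N$ and $\tilde w_N=A^{-1}w_N$. With $N'=N$ we have
\[
\big\||v_M|_M\big(|w_N|_N+N^2|\tilde w_N|_N\big)\big\|_J\lesssim M[v_M]_J\|w_N\|_{Y(J)}.
\]
Summing over $M$, and then summing the squares over $J$, we find
\begin{gather*}
\|T_N\|_I+N^{-1}\|\nabla T_N\|_I+N\big\|v^N(|\tilde w_N|+|\nabla\tilde w_N|)\big\|_I\lesssim\sqrt{\log K}\,y_N,\\
\|\nabla v^N\cdot\nabla\tilde w_N\|_I\lesssim\min(1,K/N)\,y_N.
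\end{gather*}
Write $T_N=v^NA\tilde w_N$ and integrate by parts. For $\varphi\in L^2(I;V)$ it follows that
\begin{equation}\label{orth}
\Big|\int_I\la T_N,\varphi\ra\Big|\lesssim N^{-1}\sqrt{\log K}\,y_N\|\varphi\|_{L^2(I;V)}+\min(1,K/N)\,y_N\|\varphi\|_I.
\end{equation}
Let $\Xi_N=\sum_{N'\le N}T_{N'}$, $\Xi_{1/2}=0$ and $\Xi=\max_N\|\Xi_N\|_I$. Then
\[
\|\Xi_N\|_I^2-\|\Xi_{N/2}\|_I^2=\int_I\la T_N,\Xi_N+\Xi_{N/2}\ra,\qquad
\|\Xi_N\|_{L^2(I;V)}\lesssim\sqrt{\log K}\sum_{N'\le N}N'y_{N'}.
\]
So \eqref{orth} and Schur's test give
\[
\Xi^2\lesssim\log K\sum_{N'\le N}\frac{N'}Ny_{N'}y_N+\Xi\sum_N\min(1,K/N)y_N\lesssim\log K+\Xi\sqrt{\log K}.
\]
Hence $\Xi\lesssim\sqrt{\log K}$.
\end{proof}

\subsection{Construction of the Flow}

\begin{proof}[Proof of Proposition \ref{wp}]
\emph{Uniqueness.} We use an argument of Yudovich type, as in \cite{BGT}. Let $u,v$ be solutions on $I=[0,T]$ with $u(0)=v(0)$. Put $z=u-v$, $\psi=(u+v)/2$ and $w=e^{-\lambda t}z$, where $\lambda>0$. Since $F(u)-F(v)=2|\psi|^2z+\psi^2\bar z+\frac14|z|^2z$, the $L^2$ identity for $w$ gives
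\[
\|w(t)\|^2+2\lambda\int_0^t\|w\|^2\le\Theta:=2\|\psi w\|_I^2+2\|\gamma\|_{L^\infty}\|w\|_I^2\qquad(t\in I).
\]
Let $N\ge1/T$. We have $\|\psi P_{\le N}w\|\le\|\psi\|_{L^6}\|P_{\le N}w\|_{L^3}\lesssim N^{1/2}\|w\|$. Also $\|P_{>N}w\|_{Y(I)}\lesssim(1+\lambda/N)\|w\|_I$, by \eqref{lip}. Proposition \ref{prod} then yields
\[
\Theta\le C_1\big(N+(1+\lambda/N)^2\log K\big)\|w\|_I^2+C_1/K,
\]
with $C_1$ independent of $K,N,\lambda$. For large $K$, let $N$ be the least dyadic number exceeding $(1+2C_1)^2\log K$, and let $\lambda=2C_1N$. Then $\Theta\le\lambda\|w\|_I^2+C_1/K\le\Theta/2+C_1/K$. Hence $\|z(t)\|^2\le2C_1K^{C_2t-1}$, with $C_2$ independent of $K$. Letting $K\to\infty$ we get $z=0$ for small $t$, and then on $I$ by continuation. The sign of $\gamma$ was not used, so the substitution $u\mapsto\bar u(-t)$ gives backward uniqueness.

\emph{Existence.} Let $u^N$ be the Galerkin approximation in the range of $P_{\le N}$, with $u^N(0)=P_{\le N}u_0$. It is global by the $L^2$ estimate, and
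\[
\frac d{dt}E(u^N)+D(u^N)=\la F(u^N)+f,P_{>N}(\gamma u^N)\ra=O\big(N^{-1}(1+\|u^N\|_1)^4\big).
\]
For a suitable $C$, the function $y=E(u^N)+C$ dominates $c(1+\|u^N\|_1^2)$ and satisfies $|y'|\lesssim y+y^2/N$. So on each interval $[-T,T]$ the $u^N$ with $N$ large are bounded in $V$, in terms of $T$ and $\|u_0\|_1$. A subsequence converges to a solution $u$, strongly in $C([-T,T];L^4)$ and weakly in $V$ at each time.

\emph{Energy identity.} Let $\gamma_*=\max\gamma$. Each of $E$, $D$ and $2\gamma_*E-D$ is a nonnegative quadratic form in $\nabla u$ plus a sequentially weakly continuous functional. Lower semicontinuity and Fatou's lemma give
\begin{align*}
E(u(t))+\int_s^tD(u)\,dr&\le E(u(s))&&\text{for }0=s\le t,\\
e^{2\gamma_*s}E(u(s))+\int_s^te^{2\gamma_*r}(2\gamma_*E-D)(u)\,dr&\le e^{2\gamma_*t}E(u(t))&&\text{for }s\le t=0.
\end{align*}
By uniqueness any time can serve as the initial time, so both inequalities hold for all $s\le t$. Thus $E(u)$ is locally Lipschitz, and its derivative is both at most and at least $-D(u)$.

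\emph{Continuity.} Suppose that $u_j(0)\rightharpoonup u(0)$ in $V$. By compactness and uniqueness, $u_j\to u$ in $C([-T,T];L^4)$. Hence $u_j(t_j)\rightharpoonup u(t)$ in $V$ whenever $t_j\to t$. If the data converge strongly and $t_j\ge0$, then \eqref{en} and Fatou's lemma give $\limsup E(u_j(t_j))\le E(u(t))$, so the convergence is strong. As the initial time is arbitrary, this also shows that $u\in C(\R;V)$.
\end{proof}

\section{Asymptotic Compactness}

\subsection{Localized Multiplier}

Near $\{\gamma=0\}$ both $\nabla\bh$ and $\dv\bh$ are positive, and elsewhere $\gamma$ has a positive lower bound. After multiplying $\bh$ by a small constant, we therefore have $c_0>0$ such that
\begin{equation}\label{pos}
\gamma|\xi|^2+\nabla\bh(\xi,\xi)\ge c_0|\xi|^2,\qquad\gamma+\tfrac14\dv\bh\ge c_0\qquad\text{on }\Omega.
\end{equation}
Define $\mathcal T=\bh\cdot\nabla+\frac12\dv\bh$, $\mathcal M=\gamma+\mathcal T$, $\mathcal V(w)=-\frac12\la iw,\mathcal Tw\ra$ and
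\[
q(w)=\int_\Omega\Big(\gamma|\nabla w|^2+\re\nabla\bh(\nabla w,\nabla\bar w)-\tfrac14(\Delta\dv\bh)|w|^2\Big)+\la\nabla w,w\nabla\gamma\ra-\la i\gamma w,\mathcal Tw\ra.
\]
The operator $\mathcal T$ is skew-symmetric, and
\begin{equation}\label{q}
|\mathcal V(w)|\lesssim\|w\|\|w\|_1,\qquad\|\mathcal Mw\|\lesssim\|w\|_1,\qquad q(w)\ge\tfrac{c_0}2\|w\|_1^2-C\|w\|^2.
\end{equation}

\begin{lemma}[Recovery Identity]\label{mult}
Let $w\in L^\infty(I;V)$ satisfy $Lw+i\gamma w=g\in L^\infty(I;L^2)$. Then $\mathcal V(w)$ is Lipschitz in time, and
\[
\frac d{dt}\mathcal V(w)+q(w)+\la g,\mathcal Mw\ra=\la-\Delta w+g,\gamma w\ra.
\]
\end{lemma}

\begin{proof}
After mollification in time, $w$ is smooth with values in the domain of $A$. Then
\[
\frac d{dt}\mathcal V(w)=-\la iw_t,\mathcal Tw\ra=-\la-\Delta w-i\gamma w+g,\mathcal Tw\ra.
\]
Since $\bh$ vanishes near $\Gamma$, we have $\la-\Delta w,\mathcal Tw\ra=\int\big(\re\nabla\bh(\nabla w,\nabla\bar w)-\frac14(\Delta\dv\bh)|w|^2\big)$. This is the identity. It passes to the limit in distributions, because the mollifications of $w$ and $g$ converge locally in $L^2(I;V)$ and $L^2(I;L^2)$. Finally, $\mathcal V(w)$ is continuous in time, since $w$ is continuous in $L^2$ and weakly continuous in $V$.
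\end{proof}

\subsection{Completion of the Proof of Theorem \ref{t1}}

Let $\mathscr E=E+\mathcal V$. We add \eqref{en} to Lemma \ref{mult}, taken with $w=u$ and $g=F(u)+f$. Since $\la F(u),\mathcal Tu\ra=\frac14\int(\dv\bh)|u|^4$, we get
\begin{equation}\label{ball}
\frac d{dt}\mathscr E(u)+c_0\mathscr E(u)+\mathcal K(u)=0,\qquad
\mathcal K(u)=q(u)+\int_\Omega\big(\gamma+\tfrac14\dv\bh\big)|u|^4+\la f,\mathcal Mu\ra-c_0\mathscr E(u).
\end{equation}
Recall that $\|u\|^2\le\varepsilon\|u\|_{L^4}^4+C_\varepsilon$. Together with \eqref{pos}, this shows that $\mathscr E(u)\ge c\|u\|_1^2-C$ and that $\mathcal K$ is bounded below on $V$. Hence there is a closed absorbing ball $\mathcal B$.

Now let $\phi_j$ be bounded, $t_j\to\infty$ and $u_j(t)=S_{t_j+t}\phi_j$. Along a subsequence, $u_j(0)\rightharpoonup\phi$. Then $u_j(t)\rightharpoonup u(t):=S_t\phi\in\mathcal B$ for every $t\in\R$. By \eqref{ball},
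\[
\mathscr E(u_j(0))=e^{-c_0T}\mathscr E(u_j(-T))-\int_{-T}^0e^{c_0t}\mathcal K(u_j(t))\,dt,
\]
and the same holds for $u$. By \eqref{pos}, $\mathcal K$ is sequentially weakly lower semicontinuous. As in \cite{Ba,MRW}, Fatou's lemma gives $\limsup\mathscr E(u_j(0))\le\mathscr E(\phi)+Ce^{-c_0T}$, where $C$ depends only on $\mathcal B$. Let $T\to\infty$. Then $\limsup\|\nabla u_j(0)\|\le\|\nabla\phi\|$, so $u_j(0)\to\phi$ in $V$, and Theorem \ref{crit} applies. \qed

\section{Regularity of the Attractor}

The aim of this section is the following bound.

\begin{proposition}\label{H2}
The trajectories in $\bA$ are uniformly bounded in $L^\infty(\R;H^2)\cap W^{1,\infty}(\R;L^2)$.
\end{proposition}

\subsection{Flux Estimate}

From now on $u:\R\to\bA$ is a full trajectory, and constants do not depend on its choice. Let $\delta_su(t)=u(t+s)-u(t)$ and
\[
\omega(\tau)=\sup\|\delta_su(t)\|_1,\qquad\nu(\tau)=\sup\|\delta_su(t)\|.
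\]
The suprema are over $|s|\le\tau$, $t\in\R$ and all such trajectories. The flow is uniformly continuous on the compact set $[0,1]\times\bA$, and $u_t$ is bounded in $V'$. Hence
\begin{equation}\label{small}
\lim_{\tau\to0}\omega(\tau)=0,\qquad\omega\lesssim1,\qquad\nu(\tau)\lesssim\tau^{1/2}.
\end{equation}
Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\ge0$ and $\int\eta=1$, and let $\eta_\tau(s)=\tau^{-1}\eta(s/\tau)$. For $0<\tau\le1/4$ put
\[
a(t)=\int\eta_\tau(s)u(t+s)\,ds,\qquad U=u-a,\qquad\ell=\log(1/\tau).
\]
With the weight $\theta(t)=e^{-\kappa|t|}$, where $0<\kappa\le1$, define
\[
\sigma(\tau)=\frac1{\tau^2}\int_{|s|\le\tau}\int_\R\theta\|\delta_su\|^2\,dt\,ds,\qquad
\Sigma(\tau)=\int_0^\tau\sigma(r)\frac{dr}r.
\]
One may think of $\sigma(\tau)$ as the energy at time scale $\tau$, and of $\Sigma(\tau)$ as the energy at all shorter scales. We omit the argument $\tau$ when it is clear.

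\begin{lemma}\label{key}
There are $\kappa,\tau_0>0$ such that, for $0<\tau\le\tau_0$,
\begin{align}
\|U(0)\|_1^2+\int_\R\theta\|U\|_1^2&\lesssim\ell\omega\sigma+\omega^2\nu+\nu^2+\tau^2,\label{k1}\\
\Sigma&\lesssim\int_\R\theta\|U\|_1^2+\sigma.\label{k2}
\end{align}
\end{lemma}

The point of \eqref{k1} is that the logarithm multiplies only the energy at the single scale $\tau$, and comes with the small factor $\omega$.

\subsection{An Energy Identity Relative to the Time Average}

Let $\av$ denote the mean over $|s|\le\tau$, so that $\int\theta\av\|\delta_su\|^2\,dt=\tau\sigma/2$. Put
\[
F_\tau(t)=\int\eta_\tau(s)F(u(t+s))\,ds,\qquad e=F_\tau-F(a),\qquad g=F(u)-F_\tau.
\]
The function $a$ is smooth in time with values in $V$. Averaging \eqref{nls} gives
\begin{equation}\label{aeq}
p:=i(a_t+\gamma a)=-\Delta a+F_\tau+f=E'(a)+e,\qquad LU+i\gamma U=g.
\end{equation}
Since $\int\eta_\tau=1$, $\int\eta_\tau'=0$ and $u(t+s)=a+(U+\delta_su)$, we have
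\begin{gather}
U=-\int\eta_\tau\,\delta_su\,ds,\qquad a_t=-\int\eta_\tau'\,\delta_su\,ds,\qquad g=F'(u)U-\int\eta_\tau\,\mathcal R(u,\delta_su)\,ds,\label{r1}\\
e=\int\eta_\tau\,\mathcal R(a,U+\delta_su)\,ds,\qquad e_t=-\int\eta_\tau'\,\mathcal R(a,U+\delta_su)\,ds.\label{r2}
\end{gather}
In the same way, using \eqref{lip},
\begin{equation}\label{r3}
\tau\|a_t\|+\tau^2\|a_{tt}\|+\|g\|_{-1}+\tau\|\partial_tF_\tau\|_{-1}\lesssim\av\|\delta_su\|.
\end{equation}

\begin{lemma}\label{id}
The function $\Psi=E(u)-E(a)-\la p,U\ra+\mathcal V(U)$ is Lipschitz in time and satisfies
\begin{gather}
\Psi'+q(U)+\la g,\mathcal MU\ra=\Pi:=\la\mathcal R(a,U),a_t\ra-\la e_t,U\ra,\label{id1}\\
\tfrac14\|U\|_1^2-C(\nu^2+\omega^2\nu)\le\Psi,\qquad|\Psi|\le C\big(\|U\|_1^2+\omega^2\nu\big).\label{id2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\Phi=\Psi-\mathcal V(U)$. Since $p$ is smooth in $V$ and $U$ is Lipschitz in $V'$, \eqref{en} gives
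\[
\Phi'=-\la E'(u),\gamma u\ra-\la E'(a),a_t\ra-\la p_t,U\ra-\la p,u_t\ra+\la p,a_t\ra.
\]
From $u_t=-iE'(u)-\gamma u$ and the definition of $p$,
\[
-\la p,u_t\ra=\la E'(u),a_t+\gamma a\ra+\la p,\gamma u\ra,\qquad\la p,a_t\ra=-\la p,\gamma a\ra.
\]
Therefore
\[
\Phi'=-\la E'(u)-p,\gamma U\ra+\la E'(u)-E'(a),a_t\ra-\la p_t,U\ra.
\]
Here $E'(u)-p=-\Delta U+g$ and $p_t=-\Delta a_t+F'(a)a_t+e_t$. Since $\Delta$ and $F'(a)$ are symmetric, the last two terms add up to $\Pi$. Adding Lemma \ref{mult} for $w=U$ proves \eqref{id1}.

Next,
\[
\Phi=\tfrac12\|\nabla U\|^2+\int_\Omega\Big(\tfrac14|u|^4-\tfrac14|a|^4-\re F(a)\overline U\Big)-\la e,U\ra.
\]
The integrand is nonnegative by convexity, and is at most $C(|u|^2+|a|^2)|U|^2$. By \eqref{rem} and \eqref{r2}, $\|e\|\lesssim\omega^2$. Also $\|U\|\le\nu$. With \eqref{q} this gives \eqref{id2}.
\end{proof}

\subsection{Completion of the Proof of Lemma \ref{key}}

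\emph{The multiplier term.} For $\varepsilon>0$, cover the compact set $\bA$ by finitely many $L^6$-balls of radius $\varepsilon$ with centers in $L^\infty$. Then $\|F'(u)U\|\le C\varepsilon^2\|U\|_1+C_\varepsilon\|U\|$, and \eqref{r1} gives
\[
\|g\|\le C\varepsilon^2\|U\|_1+C_\varepsilon\nu+C\omega\av\|\delta_su\|_1.
\]
Fix $\varepsilon$ small. By \eqref{q} and \eqref{id1},
\[
\Psi'+\tfrac{c_0}4\|U\|_1^2\le\mathcal S:=|\Pi|+C\nu^2+C\omega^2\av\|\delta_su\|_1^2.
\]
Multiply by $\theta$ and integrate, first over $\R$ and then over $(-\infty,0)$. The terms at infinity vanish because $\Psi$ is bounded. We have $|\theta'|=\kappa\theta$, and we fix $\kappa$ so that $C\kappa\le c_0/8$ for the constant in \eqref{id2}. We obtain
\begin{equation}\label{p1}
\|U(0)\|_1^2+\int\theta\|U\|_1^2\lesssim\int\theta\mathcal S+\nu^2+\omega^2\nu.
\end{equation}

\emph{The increments in $V$.} Differentiate the equation for $a$ in \eqref{aeq} and pair it with $a_t$. This gives
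\[
\|\nabla a_t\|^2\le\|a_{tt}\|\|a_t\|+\|\partial_tF_\tau\|_{-1}\|a_t\|_1.
\]
By \eqref{r3}, $\|a_t\|_1^2\lesssim\tau^{-3}\av\|\delta_su\|^2$. Write $\delta_su=\delta_sU+\delta_sa$, and note that $\theta(t+s)\sim\theta(t)$ for $|s|\le1$. For $|s|\le\tau$ we get
\begin{equation}\label{p2}
\int\theta\|\delta_su\|_1^2\lesssim\int\theta\|U\|_1^2+\tau^2\int\theta\|a_t\|_1^2\lesssim\int\theta\|U\|_1^2+\sigma.
\end{equation}

\emph{The flux.} By \eqref{r1}, $|U|+\tau|a_t|\lesssim\av|\delta_su|$ pointwise, and $|a|\le|u|+|U|$. Then \eqref{rem}, \eqref{r2} and the inequalities of Young and Jensen give
\[
|\Pi|\lesssim\tau^{-1}\av\int_\Omega\big(|u|+|\delta_su|\big)|\delta_su|^3.
\]
Let $I$ be an interval of length one. The function $z=\delta_su$ is a difference of two solutions. By \eqref{XY}, $\|z\|_{X(I)}\lesssim\omega$ and $\|z\|_{Y(I)}\lesssim\|z\|_I$. Apply Proposition \ref{prod} with $w=z$, and with $v=u$ or $v=z$:
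\[
\int_I\!\int_\Omega(|u|+|z|)|z|^3\le\big(\|uz\|_I+\|z^2\|_I\big)\|z^2\|_I\lesssim\omega\big(\log K\,\|z\|_I^2+K^{-1}\big).
\]
Choose $K\sim\tau^{-3}$ and sum over $I=[j,j+1]$ with weights $\theta(j)$. The result is
\begin{equation}\label{p3}
\int\theta|\Pi|\lesssim\ell\omega\sigma+\tau^2.
\end{equation}
Insert \eqref{p2} and \eqref{p3} in \eqref{p1}. By \eqref{small}, the term $C\omega^2\int\theta\|U\|_1^2$ can be absorbed when $\tau$ is small. Since $\omega^2\sigma\lesssim\ell\omega\sigma$, this proves \eqref{k1}.

\emph{Proof of \eqref{k2}.} By Tonelli's theorem,
\[
\Sigma(\tau)\le\frac12\int_{|s|\le\tau}\frac{ds}{s^2}\int\theta\|\delta_sa+\delta_sU\|^2\,dt.
\]
By \eqref{r3}, the contribution of $\delta_sa$ is $\lesssim\tau\int\theta\|a_t\|^2\lesssim\sigma$. For $y=\theta^{1/2}U$, Plancherel's theorem in time gives
\[
\int_\R\frac{ds}{s^2}\int_\R\|\delta_sy\|^2\,dt=c\int_\R|\xi|\,\|\hat y(\xi)\|^2\,d\xi\lesssim\int_\R\big(\|y\|_1^2+\|y_t\|_{-1}^2\big)\,dt.
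\]
By \eqref{aeq}, $\|U_t\|_{-1}\lesssim\|U\|_1+\|g\|_{-1}$. So by \eqref{r3} the right side is $\lesssim\int\theta\|U\|_1^2+\tau\sigma$. Finally, $\|\theta^{1/2}\delta_sU-\delta_sy\|\lesssim|s|\,\|y(t+s)\|$ for $|s|\le1$, which contributes at most $C\int\theta\|U\|^2$. \qed

\subsection{Proof of Proposition \ref{H2}}

Let $\epsilon(\tau)$ be the supremum of $\|U(t)\|_1$ over all times and all trajectories in $\bA$. Translates of trajectories are trajectories, so a uniform bound on $\|U(0)\|_1$ is a bound on $\epsilon$. We will use the following implication for small $\tau$:
\begin{equation}\label{camp}
\epsilon\lesssim\varphi\ \Longrightarrow\ \omega\lesssim\varphi,\qquad\text{when }\varphi=1/\ell\ \text{ or }\ \varphi=\tau^\beta,\ 0<\beta\le3/4.
\end{equation}
To prove it, note that $\|a_t\|_1\lesssim\omega/\tau$. Hence $\omega(\lambda\tau)\le C\lambda\omega(\tau)+2\epsilon(\tau)$ for $0<\lambda<1$. For both choices of $\varphi$ we have $\varphi(\tau)\le\lambda^{-3/4}\varphi(\lambda\tau)$ when $\tau\le1/4$. Fix $\lambda$ with $C\lambda^{1/4}\le1/2$. Then $(\omega/\varphi)(\lambda\tau)\le\frac12(\omega/\varphi)(\tau)+C'$, and iteration gives \eqref{camp}.

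We have $\sigma\lesssim\nu^2/\tau\lesssim1$, so \eqref{k2} shows that $\Sigma(\tau_0)\lesssim1$. Moreover $\tau\Sigma'=\sigma$. Since $\sigma(r)\ge\sigma(\tau)/4$ for $\tau\le r\le2\tau$, we also have $\sigma(\tau)\lesssim\Sigma(2\tau)$. Lemma \ref{key} and \eqref{small} give
\begin{equation}\label{hole}
\Sigma\le C_3(1+\ell\omega)\,\tau\Sigma'+C_3\tau^{1/2}\qquad(0<\tau\le\tau_0).
\end{equation}

\medskip\noindent\textbf{Step 1: Removing the logarithm}

By \eqref{small}, there is $\tau_1\le\tau_0$ such that $C_3(1+\ell\omega)\le\ell/3$ for $\tau\le\tau_1$. In this range \eqref{hole} gives
\[
(\ell^3\Sigma)'=\frac{3\ell^2}\tau\Big(\frac\ell3\,\tau\Sigma'-\Sigma\Big)\ge-3C_3\ell^2\tau^{-1/2}.
\]
Integrating from $\tau$ to $\tau_1$ we get $\Sigma\lesssim\ell^{-3}$, and hence $\sigma\lesssim\ell^{-3}$. Now \eqref{k1} gives $\epsilon\lesssim1/\ell$, and \eqref{camp} gives $\ell\omega\lesssim1$.

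\medskip\noindent\textbf{Step 2: H\"older continuity}

By Step 1, \eqref{hole} becomes $\Sigma\le\alpha^{-1}\tau\Sigma'+C_3\tau^{1/2}$ for some $\alpha\in(0,1/4]$. Then $(\tau^{-\alpha}\Sigma)'\ge-C\tau^{-\alpha-1/2}$, and the right side is integrable at $0$. So $\Sigma\lesssim\tau^\alpha$ and $\sigma\lesssim\tau^\alpha$. By \eqref{k1} and \eqref{camp}, $\omega\lesssim\tau^{\alpha/2}$.

\medskip\noindent\textbf{Step 3: Raising the exponent}

For $s>0$, the equation for $z=\delta_su$ gives $\|z_t\|_{-1}\lesssim\omega(s)$. Hence
\[
\|\delta_s^2u\|^2\le\|\delta_sz\|_1\|\delta_sz\|_{-1}\lesssim s\,\omega(s)^2.
\]
Since $\delta_{2s}=2\delta_s+\delta_s^2$, it follows that
\[
\frac{\|\delta_su\|}s\le\frac{\|\delta_{2s}u\|}{2s}+Cs^{-1/2}\omega(s).
\]
Iterating until the step is of order one, we find that for $\beta\ne1/2$
\begin{equation}\label{nu}
\omega\lesssim\tau^\beta\ \Longrightarrow\ \nu\lesssim\tau^{\min(1,\,\beta+1/2)}.
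\end{equation}
Suppose that $\omega\lesssim\tau^\beta$ with $0<\beta<1/2$. Then $\sigma\lesssim\nu^2/\tau\lesssim\tau^{2\beta}$, so \eqref{k1} gives $\epsilon^2\lesssim\ell\tau^{3\beta}$. By \eqref{camp}, $\omega\lesssim\tau^{4\beta/3}$. Starting from Step 2, finitely many repetitions give $\omega\lesssim\tau^{2/5}$, and one more gives $\omega\lesssim\tau^{8/15}$.

Now \eqref{nu} yields $\nu\lesssim\tau$, so $u_t$ is bounded in $L^\infty(\R;L^2)$. By \eqref{nls}, so is $Au$. Elliptic regularity bounds $u(t)$ in $H^2$ for almost every $t$, and then for every $t$ by weak continuity. \qed

\section{Proof of Theorem \ref{t2}}

\subsection{Quasistability Estimate}

Let $B(t,x)$ be a real symmetric matrix acting on $\mathbb C=\R^2$, with
\begin{equation}\label{B}
\|B\|_{L^\infty(\R;H^2)}+\|B_t\|_{L^\infty(\R;L^2)}\le R.
\end{equation}
If $u,v$ are trajectories in $\bA$, then $F(u)-F(v)=B(u-v)$ with $B=\int_0^1F'(v+r(u-v))\,dr$. By Proposition \ref{H2}, all these matrices, including $F'(u)$, satisfy \eqref{B} with the same $R$.

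\begin{lemma}\label{qs}
There are $N,C,c>0$, depending on $B$ only through $R$, with the following property. Let $j\in\{0,1\}$, and let $y\in L^\infty(\R;V)$ solve $Ly+i\gamma y=By+g$, where $\|g\|_j$ is bounded. Then for $t_0\le t$
\begin{equation}\label{qs1}
\|y(t)\|_j\le Ce^{-c(t-t_0)}\|y(t_0)\|_j+C\int_{t_0}^te^{-c(t-r)}\big(\|P_{\le N}y\|+\|g\|_j\big)\,dr.
\end{equation}
Consequently,
\begin{equation}\label{qs2}
\sup_\R\|y\|_j\lesssim\sup_\R\|y\|_{-1}+\sup_\R\|g\|_j.
\end{equation}
\end{lemma}

\begin{proof}
Write $P=P_{\le N}$ and consider, for $\Lambda>0$, the auxiliary equation
\begin{equation}\label{aux}
y_t=i\Delta y-\gamma y-iBy-\Lambda Py.
\end{equation}
By interpolation, $B$ is continuous in time with values in $H^{7/4}\subset L^\infty\cap W^{1,3}$. So the last three terms are bounded perturbations on $V$, $L^2$ and $V'$, and \eqref{aux} defines a real-linear evolution $\mathcal U(t,t_0)$ on each of these spaces. By Duhamel's formula, it suffices to choose $\Lambda$ and $N$ so that $\mathcal U$ decays exponentially on $V$ and on $L^2$. Then \eqref{qs2} follows on letting $t_0\to-\infty$.

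Fix $\mu$ so large that the quadratic form
\[
\mathcal E(y)=\tfrac12\|\nabla y\|^2+\tfrac12\la By,y\ra+\mathcal V(y)+\tfrac\mu2\|y\|^2
\]
is at least $\frac14\|y\|_1^2$. Let $\mathcal E(\cdot,\cdot)$ be the associated symmetric bilinear form. For a solution of \eqref{aux} in $V$ we have $By,Ly\in V$ and $y_t\in V'$, which justifies differentiation. With Lemma \ref{mult} we get
\[
\frac d{dt}\mathcal E(y)=-q(y)-\la By,\mathcal My\ra-\mu\la\gamma y+iBy,y\ra+\tfrac12\la B_ty,y\ra-2\Lambda\mathcal E(y,Py).
\]
We have $|\la B_ty,y\ra|\lesssim\|y\|_{L^4}^2\lesssim\|y\|^{1/2}\|y\|_1^{3/2}$. By \eqref{q}, the first four terms add up to at most $-\frac{c_0}4\|y\|_1^2+C_4\|y\|^2$, where $C_4$ does not depend on $\Lambda$ or $N$.

In $\mathcal E(P_{>N}y,Py)$ the gradient term vanishes, and $\mathcal T$ can be placed on $Py$. Hence
\[
\mathcal E(y,Py)\ge\tfrac14\|Py\|_1^2-CN^{-1}\|y\|_1^2,\qquad\|y\|^2\le\|Py\|^2+N^{-2}\|y\|_1^2.
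\]
Take $\Lambda=2C_4$ and then $N$ large. We obtain $\frac d{dt}\mathcal E(y)\le-\frac{c_0}8\|y\|_1^2$, which gives exponential decay on $V$.

Let $\mathcal U^*$ denote the adjoint with respect to $\la\cdot,\cdot\ra$. The function $r\mapsto\overline{i\,\mathcal U(t,t-r)^*\phi}$ solves \eqref{aux} with $B(r)$ replaced by $\xi\mapsto\overline{B(t-r)\bar\xi}$. This matrix is symmetric and satisfies \eqref{B}. So $\mathcal U^*$ decays exponentially on $V$, which means that $\mathcal U$ does so on $V'$. Interpolation gives the decay on $L^2$.
\end{proof}

\subsection{Proof of Part (a): Smoothness}

Write $u^{(k)}=\partial_t^ku$. We show by induction that each $u^{(k)}$ is bounded in $L^\infty(\R;V)$, uniformly over the trajectories in $\bA$. For $k=1$, apply \eqref{qs2} to $y=\delta_su/s$ with $j=1$ and $g=0$, and let $s\to0$.

Suppose that the claim holds up to order $k\ge1$. Differentiating \eqref{nls} $k$ times gives
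\begin{equation}\label{dk}
Lu^{(k)}+i\gamma u^{(k)}=F'(u)u^{(k)}+g_k,
\end{equation}
where $g_k$ is a sum of triple products of derivatives of order less than $k$ and their conjugates. In particular $u^{(k+1)}$ is bounded in $V'$. So $y=\delta_su^{(k)}/s$ is bounded in $V'$ uniformly in $s$. It solves the equation of Lemma \ref{qs} with $B=F'(u)$ and
\[
g=s^{-1}\big(\delta_sF'(u)\big)u^{(k)}(\cdot+s)+s^{-1}\delta_sg_k.
\]
Up to conjugation, each factor in each triple product in $g$ is a translate, or an average of translates, of some $u^{(l)}$ with $l\le k$. Since $V\subset L^6$, $g$ is bounded in $L^2$ uniformly in $s$. By \eqref{qs2} with $j=0$, $u^{(k+1)}$ is bounded in $L^2$.

The equations \eqref{dk} of order at most $k$ now bound $u^{(l)}$ in $H^2$ for $l\le k$. As $H^2$ is an algebra, $g$ is in fact bounded in $V$. By \eqref{qs2} with $j=1$, $u^{(k+1)}$ is bounded in $V$. This completes the induction, and shows that every $u^{(k)}$ is bounded in $H^2$.

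Finally, let $f\in H^m$, and suppose that all $u^{(k)}$ are bounded in $H^l$ for some integer $l\ge2$. Then
\[
\Delta u^{(k)}=\partial_t^k\big(F(u)+f-iu_t-i\gamma u\big)
\]
is bounded in $H^{\min(l,m)}$. By elliptic regularity, all $u^{(k)}$ are bounded in $H^{\min(l,m)+2}$. After finitely many steps we reach $H^{m+2}$. \qed

\subsection{Proof of Part (b): Finite Dimension}

Let $z$ be the difference of two trajectories in $\bA$, so that $Lz+i\gamma z=Bz$. Since $B$ is bounded, $\|z(t)\|\le e^{Ct}\|z(0)\|$ for $t\ge0$. Apply \eqref{qs1} with $j=1$, $g=0$ and $t_0=0$. For a sufficiently large fixed $T$ we get
\[
\|z(T)\|_1\le\tfrac14\|z(0)\|_1+C_T\|z(0)\|.
\]
Theorem \ref{dim}, with $S=S_T$, shows that $\bA$ has finite fractal dimension. \qed

\end{document}
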